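\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ii}{\mathrm i}
\allowdisplaybreaks

\begin{document}

\begin{center}
\large\bf Sharp mobility edge and critical statistics\\ for deformed Wigner matrices with fast decaying edges
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
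\end{center}

\begin{abstract}
Let $W$ be a real Wigner matrix and let $V$ be a diagonal matrix with i.i.d.\ entries whose density vanishes with exponent $b>1$ at its upper edge. For $\lambda$ above the critical coupling, we prove that $W+\lambda V$ has a sharp localization--delocalization transition at distance of order $N^{-1/(2b)}$ from the spectral edge. Closer to the edge, the eigenvalues are Poissonian and each eigenvector has a single peak. Further inside, the statistics are those of the GOE and the eigenvectors are delocalized. At the transition the eigenvalues converge to a third kind of point process, which we construct and show to depend on the law of the entries of $W$. No gap is left between the three regimes. The same trichotomy holds for the Rosenzweig--Porter model with general entries. The proofs rest on a local law and a universality theorem in which the size of the matrix plays no role.
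\end{abstract}

\tableofcontents

\section{Introduction}

The deformed Wigner matrix
\begin{equation}\label{eq:J}
J=W+\lambda V,
\end{equation}
where $W$ is an $N\times N$ Wigner matrix and $V$ is diagonal with i.i.d.\ entries, is the Anderson model on the complete graph with random hopping. Suppose that the density of the entries of $V$ vanishes like $(1-x)^b$ at its upper edge, with $b>1$. When $\lambda$ exceeds a constant $\lambda_+$, the limiting density of states of $J$ vanishes at its upper edge $L_+$ with the same exponent. Lee and Schnelli \cite{LS} discovered that the largest eigenvalues then follow the order statistics of $V$, on the scale $N^{-1/(b+1)}$. Each of the corresponding eigenvectors carries the mass
\begin{equation}\label{eq:Z}
Z=1-\lambda_+^2/\lambda^2
\end{equation}
on one site. Lee and Li \cite{LL} took $J$ as the disorder of the spherical Sherrington--Kirkpatrick (SSK) model. For large $b$, they showed that the free energy inherits the Weibull fluctuation of the largest eigenvalue at low temperature, and the Gaussian fluctuation of a global linear statistic at high temperature.

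These works describe the spectrum at its very edge and on the global scale. In the bulk one expects the statistics of the Gaussian orthogonal ensemble (GOE) and delocalized eigenvectors, so a transition should occur in between. Where is it, and what does the spectrum look like there? The problem of understanding this transition was raised in \cite[Section 1]{LS}. The local law used in \cite{LS,LL} does not reach the relevant scales, and its non-optimality is singled out in \cite{LL} as the main technical obstacle for this model.

\subsection{Main contribution}

Let $\rho_N$ be the density of states at the energy $L_+-\kappa_N$, and set $g_N=ZN\rho_N^2\asymp N\kappa_N^{2b}$. We prove that
\begin{itemize}
\item if $g_N\to0$, the local statistics are Poisson and each eigenvector has mass $Z$ on one site;
\item if $g_N\to g\in(0,\infty)$, the local statistics converge to a critical point process, and the mass $Z$ is shared by a tight number of sites;
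\item if $g_N\to\infty$, however slowly, the local statistics are those of the GOE and no site has mass larger than $g_N^{-1+o(1)}$.
\end{itemize}
The critical processes are neither Poisson nor GOE, and they are distinct for distinct $g$. In contrast with the two phases that they separate, they are \emph{not universal}. For example, Bernoulli and Gaussian entries give different limits when $g$ is small.

We prove the trichotomy for a general class of potentials, which also contains the Rosenzweig--Porter model. Two of the ingredients hold for an arbitrary deterministic potential under a stability condition at a single point:
\begin{itemize}
\item a local law down to the level spacing, with no loss of $N^\epsilon$ or $\log N$;
\item a criterion for GOE statistics at a fixed energy that does not involve $N$.
\end{itemize}

\subsection{Related works}

\subsubsection{Deformed Wigner matrix}

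The limiting density of \eqref{eq:J} was found by Pastur \cite{Pastur} and analyzed by Biane \cite{Biane}. When it has square-root edges, bulk universality was proved in \cite{LSSY}. For fast decaying edges the closest work is \cite{LS}, whose theorems concern a fixed number of extreme eigenvalues. The transition found here occurs at eigenvalues with index of order $N^{(b-1)/(2b)}$. The peak of the extreme eigenvectors has also been studied in physics, for Hessians of vector spin glasses \cite{FNPR}.

Cipolloni, Erd\H os and Henheik \cite{CEH} recently proved local laws and eigenvector bounds for arbitrary deformations, and used them to exhibit a mobility edge for eigenvectors in an example with small coupling. Their local law is more general than ours and has a smaller averaged error on mesoscopic scales. It requires $N\eta\rho\ge N^\epsilon$ and loses factors $N^\epsilon$, so it does not resolve the critical window. For $g_N\ge N^\epsilon$, our delocalization bound is of the same kind as their Corollary 2.4.

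\subsubsection{Rosenzweig--Porter model and other transitions}

Consider $V+\sqrt t\,W$ with Gaussian $W$. Poisson statistics for $Nt\le N^{-\epsilon}$ are due to von Soosten and Warzel \cite{vSW}, and GOE statistics for $Nt\ge N^{\epsilon}$ follow from the theorem of Landon, Sosoe and Yau \cite{LSY}. For the eigenvectors in the second regime, see \cite{vSW2,Benigni,FSS}. In the critical case $Nt\asymp1$, the two-point function for complex Gaussian entries was obtained from exact formulas \cite{Pandey,KS} and studied by diagrammatic perturbation theory \cite{AJS}. We are not aware of an earlier construction of the critical process for real or for non-Gaussian entries. Localization transitions for other mean-field matrices are studied in \cite{ABL,ADK,FSYY}.

\subsection{Organization of the paper}

Section \ref{sec:results} contains the statements, and Section \ref{sec:prelim} collects standard tools. The local law is proved in Section \ref{sec:local}. In Section \ref{sec:removal} we estimate the effect of deleting sites. Universality is proved in Section \ref{sec:univ}, and the critical process is studied in Section \ref{sec:critical}. The trichotomy is proved in Section \ref{sec:three}. Its hypothesis is checked for our two models in the Appendix.

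\section{Model and main results}\label{sec:results}

\subsection{Definition of the model}

\begin{definition}\label{def:W}
A Wigner matrix is $W=N^{-1/2}X$, where $X$ is real symmetric with independent entries on and above the diagonal. The off-diagonal entries are copies of a random variable $\xi$, and the diagonal entries are copies of a random variable $\xi'$. Both are centered, have all moments finite and do not depend on $N$, and $\E\xi^2=1$.
\end{definition}

The entries of $V$ are independent of $W$ and have the Jacobi law
\[
d\mu(x)=h(x)(1+x)^a(1-x)^b\mathbf 1_{[-1,1]}(x)\,dx,\qquad a>-1,\quad b>1,
\]
where $h\in C^1([-1,1])$ is positive. Set
\[
\lambda_+^2=\int\frac{d\mu(x)}{(1-x)^2},\qquad L_+=\lambda+\frac1\lambda\int\frac{d\mu(x)}{1-x},\qquad C_\mu=\frac{2^ah(1)}{(\lambda Z)^{b+1}},
\]
where $\lambda>\lambda_+$ is fixed and $Z\in(0,1)$ is given by \eqref{eq:Z}. We consider deterministic energies
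\[
E_N=L_+-\kappa_N,\qquad \kappa_N\to0,\qquad N^{1/(b+1)}\kappa_N\to\infty .
\]
The last condition only excludes the extreme eigenvalues treated in \cite{LS}. Let $\lambda_\alpha$ and $u_\alpha$ be the eigenvalues and orthonormal eigenvectors of $J$, and put
\[
\rho_N=C_\mu\kappa_N^b,\qquad g_N=ZN\rho_N^2,\qquad \Xi_N=\sum_\alpha\delta_{N\rho_N(\lambda_\alpha-E_N)}.
\]
Convergence of point processes is in law for the vague topology. We write $\Sine$ for the bulk limit of the GOE with intensity one.

\subsection{Main results}

We first introduce the critical process. Let $f_K(s)=K/(s^2+K^2)$.

\begin{theorem}[Critical process]\label{thm:critical}
Let $g>0$, and let $\vartheta$ be a centered real random variable with variance one and all moments finite. Let $H_n$ be the $n\times n$ symmetric matrix with independent entries that are uniform on $[-n/2,n/2]$ on the diagonal and distributed as $\sqrt g\,\vartheta$ above it. The eigenvalues of $H_n$ converge to a stationary point process $\Xi_{g,\vartheta}$ of intensity one, with the following properties.
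\begin{enumerate}
\item As $K\to\infty$,
\[
\Var\,\Xi_{g,\vartheta}(f_K)=\frac{\pi}{2(K+\pi g)}+O(K^{-5/2}).
\]
In particular $\Xi_{g,\vartheta}$ is neither Poisson nor $\Sine$, and its law determines $g$.
\item If $|\vartheta|$ and $|\tilde\vartheta|$ have different laws, then so do $\Xi_{g,\vartheta}$ and $\Xi_{g,\tilde\vartheta}$ for all sufficiently small $g$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Main theorem: eigenvalues]\label{thm:values}
\leavevmode
\begin{enumerate}
\item If $g_N\to0$, then $\Xi_N$ converges to the Poisson process of intensity one.
\item If $g_N\to g\in(0,\infty)$, then $\Xi_N$ converges to $\Xi_{g,\vartheta}$, where $\vartheta=\sqrt Z\,\xi+\sqrt{1-Z}\,\xi_{\rm G}$ and $\xi_{\rm G}$ is a standard Gaussian independent of $\xi$.
\item If $g_N\to\infty$, then $\Xi_N$ converges to $\Sine$.
\end{enumerate}
\end{theorem}

Here the law of $|\vartheta|$ determines that of $|\xi|$, as one sees from the real part of the characteristic function. So the limit at the mobility edge does depend on the entries of $W$.

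For a unit vector $u$, let $\mathsf m_k(u)$ be the sum of the $k$ largest of the numbers $u(i)^2$. Fix $B>0$, and let $\mathcal I$ be the set of indices $\alpha$ whose point in $\Xi_N$ lies in $[-B,B]$. A maximum over the empty set is zero.

\begin{theorem}[Main theorem: eigenvectors]\label{thm:vectors}
\leavevmode
\begin{enumerate}
\item If $g_N\to0$, then $\max_{\alpha\in\mathcal I}|\mathsf m_k(u_\alpha)-Z|\to0$ in probability for each fixed $k\ge1$.
\item If $g_N\to g\in(0,\infty)$, then for each $\epsilon>0$,
\[
\lim_{k\to\infty}\limsup_{N\to\infty}\P\Big(\max_{\alpha\in\mathcal I}|\mathsf m_k(u_\alpha)-Z|>\epsilon\Big)=0 .
\]
\item If $g_N\to\infty$, then $\P\big(\max_{\alpha\in\mathcal I}\mathsf m_1(u_\alpha)\le g_N^{-1+\epsilon}\big)\to1$ for each $\epsilon>0$.
\end{enumerate}
\end{theorem}

Both theorems are cases of a general one. From now on we use units in which the off-diagonal entries have variance one, and write
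\[
H=D+X,\qquad D=\diag(d_1,\dots,d_N).
\]

\begin{theorem}[General potentials]\label{thm:general}
Let $X$ be as in Definition \ref{def:W}. Let the $d_i$ be i.i.d.\ and independent of $X$, with density $\nu/N$, where $\nu=\nu_N$. Let $x=x_N\in\R$ and $\gamma=\nu(x)>0$. Suppose that there are $\ell=\ell_N$ and a constant $R<1$ such that
\begin{equation}\label{eq:flat}
\frac{\ell}{\gamma+\gamma^{-1}}\to\infty,\qquad |\nu(x+s)-\gamma|\le\frac{\gamma|s|}{\ell}\ \text{ for }|s|\le\ell,\qquad \int_{|s|>\ell}\frac{\nu(x+s)}{s^2}\,ds\to R .
\end{equation}
Then the conclusions of Theorems \ref{thm:values} and \ref{thm:vectors} hold for $H$, with
\[
Z=1-R,\qquad g_N=\frac{\gamma^2}Z,\qquad E=x-\pv\int\frac{\nu(x+s)}{s}\,ds,\qquad \Xi_N=\sum_\alpha\delta_{\gamma(\lambda_\alpha-E)/Z}.
\]
\end{theorem}

\begin{corollary}[Rosenzweig--Porter model]\label{cor:RP}
Suppose instead that the entries of $V$ have a density $\varsigma$ that is positive and Lipschitz near $e\in\R$, and let $0<t_N\to0$. Then the conclusions of Theorems \ref{thm:values} and \ref{thm:vectors} hold for $V+\sqrt{t_N}\,W$, with $E_N=e$, $\rho_N=\varsigma(e)$, $Z=1$ and $g_N=Nt_N\varsigma(e)^2$.
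\end{corollary}

\subsection{Outline of the proof}

\begin{definition}
A real symmetric random matrix of any size is \emph{standard} if its entries on and above the diagonal are independent and centered, their moments of every order are bounded by a given sequence, and the off-diagonal entries have variance one. It is \emph{almost standard} if the last condition is allowed to fail for one pair $X_{ij}=X_{ji}$.
\end{definition}

For deterministic $D$, let $G(z)=(H-z)^{-1}$ and
\[
\Omega(z)=z+\tr G(z),\qquad \Phi(\omega)=\omega-\sum_i\frac1{d_i-\omega},\qquad q(\omega)=\sum_i\frac1{|d_i-\omega|^2}.
\]
Then $\Im\Phi(\omega)=(1-q(\omega))\Im\omega$, and Pastur's equation reads $\Phi(\Omega(z))\approx z$. For $\sigma\in(0,1]$, we call $\omega$ \emph{$\sigma$-stable} if $q(\omega)\le1$ and $\Re\Phi'(\omega)\ge\sigma$. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable, or of the operator norm of a random matrix.

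\begin{theorem}[Local law]\label{thm:local}
Let $X$ be almost standard, and let $\omega\in\C^+$ be $\sigma$-stable with $q(\omega)<1$. Put
\[
z=\Phi(\omega),\qquad M=\Im z\,\Im\omega,\qquad \psi=\sqrt{\Im\omega/\Im z},\qquad m_i=(d_i-\omega)^{-1}.
\]
Then for all $p\ge1$ and all $i,j$,
\[
\|\Omega(z)-\omega\|_p\le C_p(1+M^{-C})\psi,\qquad \|G_{ij}(z)\|_p\le C_p(1+M^{-C})|m_im_j|^{1/2}.
\]
The exponent $C$ depends only on $\sigma$, and $C_p$ depends only on $p$, $\sigma$ and the moment bounds.
\end{theorem}

\begin{theorem}[Universality]\label{thm:univ}
Fix $\sigma$. Consider a sequence of deterministic $D$, standard $X$ and $\sigma$-stable points $\omega_0$ such that $q(\omega_0)=1$ and $y=\Im\omega_0\to\infty$. Let $E=\Phi(\omega_0)\in\R$. Then $\sum_\alpha\delta_{y(\lambda_\alpha-E)/\pi}$ converges to $\Sine$. Moreover, for fixed $B,\epsilon>0$, with probability tending to one, $\mathsf m_1(u_\alpha)\le y^{-2+\epsilon}$ whenever $y|\lambda_\alpha-E|\le B$.
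\end{theorem}

Near the mobility edge $N$ is not a useful large parameter, so no union bound over the sites is available. We weight the site $i$ by $|m_i|^2$ instead, and use that these weights sum to at most one. For the local law, we combine this with the usual Schur complement argument \cite{BK} and a bootstrap in the hyperbolic metric. For Wigner matrices, local laws in $L^p$ without logarithmic losses go back to \cite{CMS}.

The next step is to show that deleting a site with large $|d_j|$ acts on the local statistics as a shift of the energy by $1/d_j$, up to an error of order $d_j^{-2}$. For Theorem \ref{thm:univ} we follow the three-step strategy \cite{EY}, with a four moment comparison in the manner of \cite{TV}. Deleting sites reduces the Gaussian-divisible matrix to one of size about $y$, to which \cite{LSY} applies.

At criticality we keep the boundedly many resonant sites and delete the sites at intermediate distance. The far sites cannot be deleted, since their total weight is $R$. We show that their block has a spectral gap and take its Schur complement. This rescales energies by $Z$ and adds the Gaussian part of $\vartheta$.

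\subsection{Remarks}

A diagonal argument and Corollary \ref{cor:RP} show that $\Xi_{g,\vartheta}$ tends to the Poisson process as $g\to0$ and to $\Sine$ as $g\to\infty$.

Theorem \ref{thm:univ} also gives GOE statistics for $J$ at every fixed energy $e$ at which the limiting density is positive. Indeed, for $H=\sqrt NJ$, the function $N^{-1/2}\Phi(\sqrt Nw)$ converges locally uniformly on $\C^+$ to $w-\int(\lambda v-w)^{-1}d\mu(v)$. This limit takes the value $e$ at a point of $\C^+$, where its derivative has positive real part, and Hurwitz's theorem provides $\omega_0$.

We do not treat the coupling $\lambda=\lambda_+$, and we do not have closed formulas for the correlation functions of $\Xi_{g,\vartheta}$.

\section{Preliminaries}\label{sec:prelim}

Constants may depend on $\sigma$, on the moment bounds and on test functions. They never depend on the size of the matrix or on $D$. We write $\eta=\Im z$.

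\subsection{Hyperbolic metric}

Let $\varrho$ be the distance on $\C^+$ with length element $|dz|/\eta$. For an analytic map $\Psi:\C^+\to\C^+$, the Schwarz--Pick lemma and the Nevanlinna representation give
\begin{equation}\label{eq:pick}
\varrho(\Psi(z),\Psi(z'))\le\varrho(z,z'),\qquad |\Psi'|\le\Im\Psi/\eta,\qquad |\Psi''|\le2\Im\Psi/\eta^2 .
\end{equation}
We also use $|z-z'|\le(e^{\varrho(z,z')}-1)\Im z'$. Let $G_T$ be the $T\times T$ block of $G$. The Ward identity gives $\|G_T'\|\le\|G_T\|/\eta$, and hence
\begin{equation}\label{eq:Glip}
\|G_T(z)\|\le e^{\varrho(z,z')}\|G_T(z')\| .
\end{equation}

\subsection{Schur complement}

A superscript $(T)$ means that the rows and columns in $T$ are deleted. Put $\Sigma_T=z-X_{TT}+X_{TT^c}G^{(T)}X_{T^cT}$. Then
\begin{equation}\label{eq:schur}
G_T=(D_T-\Sigma_T)^{-1},\qquad \Omega-\Omega^{(i)}=\frac{\Sigma_i'}{d_i-\Sigma_i}=\Sigma_i'G_{ii}.
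\end{equation}
The second identity is the logarithmic derivative of $\det(H-z)=(d_i-\Sigma_i)\det(H^{(i)}-z)$. Both $\Omega$ and $\Sigma_i$ map $\C^+$ to itself. In particular $|\Omega-\Omega^{(i)}|\le1/\eta$. If $X$ is standard, then $\E[\Sigma_i\,|\,H^{(i)}]=\Omega^{(i)}$.

If $X$ is almost standard and $|T|\le2$, then
\begin{equation}\label{eq:lde}
\|\Sigma_T-\Omega\|\le\Lambda_T(z)\Big(\sqrt{\Im\Omega/\eta}+1/\eta\Big),\qquad\text{where }\|\Lambda_T(z)\|_p\le C_p .
\end{equation}
To see this, condition on $H^{(T)}$. The mean of $X_{TT^c}G^{(T)}X_{T^cT}$ is $\tr G^{(T)}+O(1/\eta)$, where the error comes from the exceptional pair. Its centered entries have $L^p$ norm at most $C_p\|G^{(T)}\|_{\HS}$, by the Marcinkiewicz--Zygmund inequalities \cite[Appendix D]{BK}. Finally, $\|G^{(T)}\|_{\HS}^2\le(\Im\Omega+2/\eta)/\eta$ and $\Im\Omega\ge\eta$.

Let $\Psi$ be a function of a symmetric matrix with independent entries, and let $\Psi^{(i)}$ be any function that does not depend on the $i$-th row. Revealing the rows one at a time gives the Efron--Stein bound
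\begin{equation}\label{eq:ES}
\Var\Psi\le\sum_i\E|\Psi-\Psi^{(i)}|^2 .
\end{equation}

\subsection{Inverting $\Phi$}

\begin{lemma}\label{lem:inverse}
Let $\omega_0\in\C$ be $\sigma$-stable, and suppose that $|d_i-\omega_0|\ge r$ for all $i$. On the disc $|\zeta-\omega_0|\le\sigma r/32$ we have $\Re\Phi'\ge\sigma/2$ and $|\Phi(\zeta)-\Phi(\zeta')|\ge\frac\sigma2|\zeta-\zeta'|$. Consequently $\Phi$ has an analytic inverse $\omega(z)$ on $|z-\Phi(\omega_0)|<\sigma^2r/64$, with values in that disc and $|\omega'|\le2/\sigma$.
\end{lemma}

\begin{proof}
For $|\zeta-\omega_0|\le r/2$ we have $|\Phi''(\zeta)|\le16\sum_i|d_i-\omega_0|^{-3}\le16/r$.
\end{proof}

\subsection{Helffer--Sj\"ostrand formula}

Let $f\in C_c^\infty(\R)$ be real, let $k\ge1$, and let $\mathcal U$ be a bounded complex neighborhood of the support of $f$. An almost analytic extension of $f$ of order $k$ provides a function $\chi$, supported in $\mathcal U$ and with $|\chi(w)|\le C|\Im w|^k$, such that for $E\in\R$ and $\Delta>0$,
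\begin{equation}\label{eq:HS}
\tr f\Big(\frac{H-E}{\Delta}\Big)=\Re\int_{\C^+}\chi(w)\,\Delta\,\Omega(E+\Delta w)\,d^2w .
\end{equation}
By Stokes' theorem, the right side is unchanged if we subtract from $\Omega(E+\Delta w)$ a function that is analytic in $\mathcal U$ and real on $\R$. Since $k$ is arbitrary, fixed negative powers of $\Im w$ in our estimates are harmless.

\subsection{Two limit theorems}

In what follows, $\Gamma$ is a GOE matrix whose off-diagonal entries have variance one.

\begin{lemma}[{\cite[Theorem 2.2]{LSY}}]\label{lem:LSY}
Fix $\epsilon>0$. Let $\eta_*\ge n^{-1+\epsilon}$, $\ell_*\le n^{-\epsilon}$ and $n^\epsilon\eta_*\le\mathsf t\le n^{-\epsilon}\ell_*^2$. Suppose that the deterministic numbers $e_1,\dots,e_n\in[-1,1]$ satisfy
\[
c\le\frac1n\Im\sum_j\frac1{e_j-\zeta}\le C\qquad\text{for }|\Re\zeta|\le\ell_*,\quad\eta_*\le\Im\zeta\le10 .
\]
Let $\rho_{\mathsf t}$ be the density of the free convolution of their empirical measure with the semicircle law of variance $\mathsf t$. If $|E|\le\ell_*/2$, then the eigenvalues of $\diag(e_j)+\sqrt{\mathsf t/n}\,\Gamma$, centered at $E$ and multiplied by $n\rho_{\mathsf t}(E)$, converge to $\Sine$.
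\end{lemma}

The statement in \cite{LSY} is for all correlation functions. It implies convergence in law because these determine $\Sine$.

\begin{lemma}[\cite{BGK}]\label{lem:clt}
Let $\mathbf x$ have i.i.d.\ entries with the law of $\xi$. Let $A_n$ be deterministic real symmetric matrices with $\|A_n\|\to0$ and $\Var(\mathbf x^TA_n\mathbf x)\to v<\infty$. Then $\mathbf x^TA_n\mathbf x-\tr A_n$ converges in law to a centered Gaussian of variance $v$.
\end{lemma}

The hypothesis in \cite{BGK} is $\|A_n\|/\|A_n\|_{\HS}\to0$. It holds if $v>0$, and the case $v=0$ is trivial. If $\xi^2\equiv1$, one first deletes the diagonal of $A_n$.

\section{Local law: proof of Theorem \ref{thm:local}}\label{sec:local}

By translation, assume that $\omega=\ii y$. We prove that for $|T|\le2$,
\begin{equation}\label{eq:local}
\|\Omega(z)-\omega\|_p+\|\Sigma_T(z)-\omega\|_p\le C_p(1+M^{-C})\psi,\qquad \|G_T(z)\|_p\le C_p(1+M^{-C})/y .
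\end{equation}
This implies the theorem. Indeed, with $\Theta=\Sigma_T-\omega$ and $m=\diag(m_i)_{i\in T}$, we have $G_T=m+m\Theta m+m\Theta G_T\Theta m$, while $|m_i|\le1/y$ and $\psi=yM^{-1/2}$.

\medskip\noindent{\bf Step 1: a stable path.} For $s\ge y$ we have $q(\ii s)<1$ and
\[
\Re\Phi'(\ii s)=1-q(\ii y)+\sum_i\Big[\frac{s^2-y^2}{(d_i^2+y^2)(d_i^2+s^2)}+\frac{2s^2}{(d_i^2+s^2)^2}\Big].
\]
Since $d_i^2+s^2\le(d_i^2+y^2)s^2/y^2$, each bracket is at least $y^2/(d_i^2+y^2)^2$, which is half its value at $s=y$. Hence $\ii s$ is $\sigma/2$-stable. In particular $\partial_s\Im\Phi(\ii s)\ge\sigma/2$, and also $|\Phi'(\ii s)|\le2$.

Let $\epsilon=\sigma/400$ and $\delta=\sigma\epsilon/4$. For $k\ge0$, define $\omega_k=\ii s_k$ with $s_k\ge y$ and $z_k=\Phi(\omega_k)$ by $\Im z_k=e^{k\delta}\Im z$. Then $\varrho(z_k,z_{k+1})\le\epsilon$. Since $\Im\Phi(\ii s)/s$ is increasing, we also have $\varrho(\omega_k,\omega_{k+1})\le\delta\le\epsilon$. Let $M_k$ and $\psi_k$ be the parameters of $\omega_k$, so that $M_l\ge e^{(l-k)\delta}M_k$ for $l\ge k$. Set
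\[
\mathcal A_k=\{\varrho(\Omega(z_l),\omega_l)\le\epsilon\text{ for all }l\ge k\}.
\]
This event holds surely for large $k$, because $|\Omega(z_l)-\omega_l|\le2N/\Im z_l$.

\medskip\noindent{\bf Step 2: one step down.} We claim that if $M_k\ge1$, then
\begin{equation}\label{eq:onestep}
\|\mathbf 1_{\mathcal A_{k+1}}G_T(z_k)\|_p\le C_p/s_k,\qquad \|\mathbf 1_{\mathcal A_{k+1}}(\Omega(z_k)-\omega_k)\|_p\le C_p\psi_k .
\end{equation}
Work on $\mathcal A_{k+1}$. For $l\ge k$, \eqref{eq:pick} gives $\varrho(\Omega(z_l),\omega_l)\le3\epsilon$. Using \eqref{eq:lde}, we deduce
\[
|\Omega(z_l)-\omega_l|\le4\epsilon s_l,\qquad \|\Sigma_T(z_l)-\Omega(z_l)\|\le3\Lambda_T(z_l)\psi_l .
\]
Let $\tau$ be the first $l\ge k$ with $12\Lambda_T(z_l)\le M_l^{1/2}$. Markov's inequality gives $\P(\tau>l)\le C_pe^{-p(l-k)}$ for every $p$. At $z_\tau$ we have $\|\Sigma_T-\omega_\tau\|\le s_\tau/2$, and so $\|G_T(z_\tau)\|\le2/s_k$. By \eqref{eq:Glip}, $\|G_T(z_k)\|\le2e^{\epsilon(\tau-k)}/s_k$. This proves the first bound.

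Next, put $\Upsilon_i=\Sigma_i-\Omega$ at $z_k$. Expanding $G_{ii}=(d_i-\Omega-\Upsilon_i)^{-1}$ and summing over $i$ gives
\[
\Phi(\Omega)-z_k=\sum_i\frac{\Upsilon_i+\Upsilon_i^2G_{ii}}{(d_i-\Omega)^2}.
\]
Here $|d_i-\Omega|\ge|d_i-\omega_k|/2$ and $q(\omega_k)\le1$. By the inequalities of Minkowski and H\"older, the $L^p$ norm of the right side on $\mathcal A_{k+1}$ is at most $C_p(\psi_k+\psi_k^2/s_k)\le C_p\psi_k$. Lemma \ref{lem:inverse} gives $|\Omega-\omega_k|\le(4/\sigma)|\Phi(\Omega)-z_k|$, and \eqref{eq:onestep} follows. By Markov's inequality, for every $p$,
\begin{equation}\label{eq:fail}
\P(\mathcal A_{k+1}\setminus\mathcal A_k)\le C_pM_k^{-p}.
\end{equation}

\medskip\noindent{\bf Step 3: conclusion.} Let $k_0$ be the least $k$ with $M_k\ge1$. The event $\mathcal A_{k_0+1}$ and the events $\mathcal A_{k+1}\setminus\mathcal A_k$ with $k>k_0$ partition the probability space. On $\mathcal A_{k+1}$, \eqref{eq:pick} and \eqref{eq:Glip} give
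\begin{equation}\label{eq:transport}
|\Omega(z)-\omega|\le e^{(2k+3)\epsilon}y,\qquad \|G_T(z)\|\le e^{k\epsilon}\|G_T(z_k)\| .
\end{equation}
If $M\ge1$, then $k_0=0$, and \eqref{eq:onestep} gives the desired bounds on $\mathcal A_1$. On the other events we use \eqref{eq:onestep}, \eqref{eq:transport}, H\"older's inequality, and \eqref{eq:fail} with a large exponent. Their contributions to $\|\Omega(z)-\omega\|_p$ and $\|G_T(z)\|_p$ are bounded by geometric series with sums $C_pyM^{-1/2}$ and $C_p/y$.

If $M<1$, we use \eqref{eq:transport} on all the events. Since $e^{k_0\epsilon}\le CM^{-4/\sigma}$, the same summation gives $C_pM^{-C}y$ and $C_pM^{-C}/y$, and now $y\le\psi$. In both cases the bound on $\Sigma_T$ follows from \eqref{eq:lde}. \qed

\section{Removal of sites}\label{sec:removal}

Fix $\sigma$, and let $X$ be standard. For $K\ge1$ and $E\in\R$, we say that $(D,E)$ is \emph{$K$-regular} if
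\[
q(\ii K)\le1-\sigma,\qquad \Big|E+\sum_{|d_i|>K}\frac1{d_i}\Big|\le2K .
\]
A term by term comparison shows that
\begin{equation}\label{eq:trunc}
\Big|\sum_i\frac1{d_i-\ii K}-\sum_{|d_i|>K}\frac1{d_i}\Big|\le\sqrt2\,Kq(\ii K).
\end{equation}
For real $f\in C_c^\infty(\R)$ and $0<\Delta\le1$, let $\varphi(H,E)=\E\exp\big(\ii\tr f((H-E)/\Delta)\big)$.

\begin{lemma}\label{lem:removal}
Let $(D,E)$ be $K$-regular.
\begin{enumerate}
\item Let $A\subset\{j:|d_j|>K\}$ and $E^A=E+\sum_{j\in A}1/d_j$. If $|E'-E^A|\le1$, then
\[
|\varphi(H,E)-\varphi(H^{(A)},E')|\le C(K/\Delta)^6\Big(\sum_{j\in A}d_j^{-2}+|E'-E^A|\Big).
\]
\item For fixed $B$ and every $j$, we have $\E\sum_{|\lambda_\alpha-E|\le B}u_\alpha(j)^2\le CK^2/(d_j^2+K^2)$. In particular, the expected number of eigenvalues in $[E-B,E+B]$ is at most $CK^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The point $\ii K$ is $\sigma$-stable. Its image $z_*=\Phi(\ii K)$ satisfies $\sigma K\le\Im z_*\le K$, and $|z_*-E|\le5K$ by \eqref{eq:trunc}. By the local law and \eqref{eq:local},
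\[
\|\Omega(z_*)\|_p+\|\Sigma_j(z_*)\|_p\le C_pK,\qquad \|G_{jj}(z_*)\|_p\le C_p|d_j-\ii K|^{-1}.
\]
The sum in part 2 is at most $CK\Im G_{jj}(z_*)=CK|G_{jj}(z_*)|^2\Im\Sigma_j(z_*)$. This proves part 2.

For $|z-E|\le CK$ we have $e^{\varrho(z,z_*)}\le CK/\eta$. So \eqref{eq:pick} gives
\begin{equation}\label{eq:apriori}
\|\Omega(z)\|_p+\|\Sigma_j(z)\|_p\le C_pK^2/\eta ,
\end{equation}
and each of the first two derivatives costs another factor $1/\eta$.

For every $A'\subset A$, the pair $(D^{(A')},E^{A'})$ is again $K$-regular. By \eqref{eq:HS} and \eqref{eq:apriori}, the derivative of $\varphi(H^{(A)},\cdot)$ is at most $C(K/\Delta)^2$ within distance one of $E^A$. It is therefore enough to treat $A=\{j\}$ and $E'=E+1/d_j$. By \eqref{eq:schur} and Taylor's formula,
\[
\Omega(z)-\Omega^{(j)}\Big(z+\frac1{d_j}\Big)=\frac{\Sigma_j'-(\Omega^{(j)})'}{d_j}
+\frac1{d_j^2}\Big[\Sigma_j'(\Sigma_j+\Sigma_j^2G_{jj})-\int_0^1(1-s)(\Omega^{(j)})''\Big(z+\frac s{d_j}\Big)ds\Big].
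\]
Insert this in \eqref{eq:HS}, and use \eqref{eq:apriori} and $|G_{jj}|\le1/\eta$. We obtain
\[
\tr f\Big(\frac{H-E}\Delta\Big)-\tr f\Big(\frac{H^{(j)}-E'}\Delta\Big)=\frac{U_1}{d_j}+\frac{U_2}{d_j^2},\qquad \|U_1\|_2\le C(K/\Delta)^2,\quad\|U_2\|_1\le C(K/\Delta)^6 .
\]
Moreover $\E[U_1\,|\,H^{(j)}]=0$, because $\E[\Sigma_j\,|\,H^{(j)}]=\Omega^{(j)}$. The term of first order in $1/d_j$ therefore vanishes in expectation, and
\[
|\varphi(H,E)-\varphi(H^{(j)},E')|\le d_j^{-2}\big(\tfrac12\E U_1^2+\E|U_2|\big).\qedhere
\]
\end{proof}

\section{Universality: proof of Theorem \ref{thm:univ}}\label{sec:univ}

Let $m_i=(d_i-\omega_0)^{-1}$, so that $\sum_i|m_i|^2=1$ and $|m_i|\le1/y$. Let $z=E+w/y$, with $w$ in a bounded subset of $\C^+$. By Lemma \ref{lem:inverse} with $r=y$, the point $\omega(z)=\omega_0+O(1/y)$ is $\sigma/2$-stable, and $M\asymp\Im w$. Here $q(\omega(z))<1$ because $\Im z>0$. For any almost standard matrix in place of $X$, the local law gives
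\begin{equation}\label{eq:micro}
\|G_{ij}(E+w/y)\|_p\le C_p(\Im w)^{-C}|m_im_j|^{1/2}.
\end{equation}
If $y|\lambda_\alpha-E|\le B$, then $u_\alpha(i)^2\le Cy^{-1}|G_{ii}(E+\ii/y)|$. The $p$-th moments of the right side sum over $i$ to at most $C_py^{2-2p}$. This proves the statement on eigenvectors.

\medskip\noindent{\bf Step 1: adding a Gaussian component.} Let $t=y^{-1.9}$. Let $\beta_{ij}=\beta_{ji}\in\{0,1\}$ be independent with mean $(1-t)^3$, and set
\[
X'_{ij}=(1-t)^{-3/2}\beta_{ij}X_{ij},\qquad \tilde X=\sqrt{1-t}\,X'+\sqrt t\,\Gamma ,
\]
where $X$, $\beta$ and $\Gamma$ are independent. Both $X'$ and $\tilde X$ are standard. Off the diagonal, the first three moments of $\tilde X$ and $X$ agree and the fourth moments differ by $O(t)$. On the diagonal, the variances differ by $O(t)$.

Replace the entries of $X$ by those of $\tilde X$ one at a time. Let $\Psi(s)$ be $\exp(\ii\tr f(y(H-E)))$, as a function of the value $s$ of the entry $(i,j)$ that is being replaced. The $k$-th derivative of $\tr G$ is a sum of products of one entry of $G^2$ and $k-1$ entries of $G$. If $i\ne j$, each of $i$ and $j$ occurs $k$ times as an index, and if $i=j$ all $2k$ indices equal $i$. Since $\eta|(G^2)_{ij}|\le|G_{ii}G_{jj}|^{1/2}$, we obtain from \eqref{eq:HS} and \eqref{eq:micro} that
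\[
\|\Psi^{(k)}(\theta X_{ij})\|_2+\|\Psi^{(k)}(\theta\tilde X_{ij})\|_2\le C|m_im_j|^{k/2},\qquad 1\le k\le5,\quad 0\le\theta\le1 .
\]
All the matrices involved are almost standard. Expand $\Psi$ at $0$ with integral remainder, to order four if $i\ne j$ and to order two if $i=j$. The total change of $\E\Psi$ is at most
\[
C\sum_{i<j}\big(t|m_im_j|^2+|m_im_j|^{5/2}\big)+C\sum_i\big(t|m_i|^2+|m_i|^3\big)\le C(t+1/y).
\]
So it suffices to treat $H'+\sqrt t\,\Gamma$, where $H'=D+\sqrt{1-t}\,X'$.

\medskip\noindent{\bf Step 2: the spectrum of $H'$.} Let $\mathfrak m=\sum_im_i=\omega_0-E$, so that $\Im\mathfrak m=y$. Let $x'=E+t\Re\mathfrak m$, and let $e_j$ be the eigenvalues of $H'-x'$. After rescaling by $\sqrt{1-t}$, Lemma \ref{lem:inverse} and the local law apply to $H'$. In them $\Phi$ is replaced by $\Phi_t(\zeta)=(1-t)\Phi(\zeta)+t\zeta$, and $\Omega$ by $z+(1-t)\tr(H'-z)^{-1}$.

We have $\Phi_t(\omega_0)=x'+\ii ty$. Hence for $|z-x'|\le20$ the inverse of $\Phi_t$ is $\omega_0+O(1)=z+(1-t)\mathfrak m+O(1)$. It follows that
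\[
\Big\|\sum_j\frac1{e_j-\zeta}-\mathfrak m\Big\|_p\le C_p\sqrt{y/\Im\zeta}\qquad\text{for }|\zeta|\le20,\quad\Im\zeta\ge1/y .
\]
Take a union bound over a net of hyperbolic mesh $1/y$, whose size is polynomial in $y$, and use \eqref{eq:pick}. With probability tending to one,
\begin{equation}\label{eq:Hprime}
\Big|\sum_j\frac1{e_j-\zeta}-\mathfrak m\Big|\le y^{0.99}\qquad\text{for all }|\zeta|\le20\text{ with }\Im\zeta\ge y^{-0.96}.
\end{equation}
We condition on an $H'$ with this property.

\medskip\noindent{\bf Step 3: reducing the dimension.} By the orthogonal invariance of $\Gamma$, we have to study $D'+\Gamma$ at the energy $E'$ and on the scale $\Delta$, where
\[
D'=\diag(e_j/\sqrt t),\qquad E'=-\sqrt t\,\Re\mathfrak m,\qquad\Delta=(y\sqrt t)^{-1}=y^{-0.05}.
\]
Let $K=4y\sqrt t$. By \eqref{eq:Hprime} at $\zeta=4\ii ty$ and \eqref{eq:trunc}, the pair $(D',E')$ is $K$-regular with $\sigma=1/2$.

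Let $A=\{j:|e_j|>1\}$. By \eqref{eq:Hprime} at $\zeta=\ii$ and \eqref{eq:trunc},
\[
\sum_j\frac1{1+e_j^2}\le2y,\qquad \sum_{j\in A}e_j^{-2}\le4y,\qquad \sum_{j\in A}\frac1{e_j}=\Re\mathfrak m+O(y).
\]
By Lemma \ref{lem:removal}, deleting $A$ costs at most $C(K/\Delta)^6ty\le Cy^{-0.3}$. In the original units, we are left with $\diag(e_j)_{j\notin A}+\sqrt t\,\Gamma$, of some size $n\le4y$, at the energy $E''=t(\sum_{j\in A}1/e_j-\Re\mathfrak m)=O(ty)$.

\medskip\noindent{\bf Step 4: applying Lemma \ref{lem:LSY}.} For $|\zeta|\le1/2$ and $\Im\zeta\ge y^{-0.96}$, the preceding bounds give
\begin{equation}\label{eq:kept}
\Im\sum_{j\notin A}\frac1{e_j-\zeta}=y\big(1+o(1)+O(\Im\zeta)\big).
\end{equation}
Taking $\zeta=\ii c$ with $c$ small shows that $n\ge cy/2$. Lemma \ref{lem:LSY} now applies with $\eta_*=n^{-0.95}$, $\ell_*=n^{-0.1}$ and $\mathsf t=nt\asymp n^{-0.9}$. Its hypothesis follows from \eqref{eq:kept} when $\Im\zeta\le c$ and is trivial otherwise.

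It remains to find $\rho_{\mathsf t}(E'')$. For $s\in\R$, let $v(s)$ be the infimum of those $v>0$ for which $t\sum_{j\notin A}|e_j-s-\ii v|^{-2}\le1$. By \cite{Biane}, the map $s\mapsto s-t\Re\sum_{j\notin A}(e_j-s-\ii v(s))^{-1}$ is a homeomorphism of $\R$, and $\rho_{\mathsf t}$ equals $v(s)/(\pi\mathsf t)$ at the image of $s$. By Cauchy--Schwarz, this map moves points by at most $\sqrt{\mathsf t}$. So the preimage $s$ of $E''$ tends to zero, and \eqref{eq:kept} gives $v(s)=(1+o(1))ty$. Thus $n\rho_{\mathsf t}(E'')=(1+o(1))y/\pi$. \qed

\section{The critical process: proof of Theorem \ref{thm:critical}}\label{sec:critical}

\subsection{Existence}

Call a sequence of finite random configurations $\mathcal P_n\subset\R$ \emph{admissible} if it converges to the Poisson process $\mathcal P$ of intensity one and, for each $\epsilon>0$,
\[
\lim_{K\to\infty}\limsup_{n\to\infty}\P\Big(\sum_{p\in\mathcal P_n}\frac1{p^2+K^2}+\Big|\sum_{p\in\mathcal P_n,\,|p|>K}\frac1p\Big|>\epsilon\Big)=0 .
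\]
One example is given by $n$ uniform points in $[-n/2,n/2]$. Another is
\begin{equation}\label{eq:noisy}
\{p+\varepsilon_p:\ p\in\mathcal P,\ |p|\le n\},
\end{equation}
where the $\varepsilon_p$ are i.i.d.\ and integrable. In both examples the intensity is at most one. So the first sum has mean at most $\pi/K$, and the second has variance at most $2/K$. The mean of the second sum is zero in the first example, and at most $2\E|\varepsilon_p|/K$ in absolute value in the second.

\begin{lemma}\label{lem:exist}
Let $\mathcal P_n$ be admissible. Let $H(\mathcal P_n)$ be the symmetric matrix with diagonal $\mathcal P_n$ and independent copies of $\sqrt g\,\vartheta$ above the diagonal. Its eigenvalues converge to a stationary point process $\Xi_{g,\vartheta}$ that does not depend on the sequence $\mathcal P_n$.
\end{lemma}

\begin{proof}
Divide the matrix by $\sqrt g$, so that its off-diagonal part is standard. Given $\epsilon>0$, choose $K$ such that for large $n$ the pair $(D,0)$ is $K$-regular, with $\sigma=1/2$, outside an event of probability $\epsilon$. Part 2 of Lemma \ref{lem:removal} then gives tightness.

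By part 1, the deletion of all points outside $[-L,L]$ changes $\E\exp(\ii\tr f(H))$ by at most $2\epsilon+o(1)$, as $n\to\infty$ and then $L\to\infty$. For fixed $L$, the functional of the truncated matrix converges to that of $H(\mathcal P\cap[-L,L])$. Hence the functionals of $H(\mathcal P_n)$ and of $H(\mathcal P\cap[-L,L])$ have a common limit. Together with tightness, this proves convergence. Taking constant $\varepsilon_p$ in \eqref{eq:noisy} shows that the limit is stationary.
\end{proof}

\subsection{Variance of linear statistics}

We now work with $H_n$, with diagonal entries $d_i$. The identities \eqref{eq:schur} still hold, $\Sigma_i$ is independent of $d_i$, and $\E[\Sigma_i\,|\,H_n^{(i)}]=z+g\tr G^{(i)}$.

Let $I=\Im\tr G(z)$. As in Wegner's argument \cite{Wegner}, the average of $\Im G_{ii}$ over $d_i$ is at most $\pi/n$. Since $|I-I^{(i)}|\le1/\eta$, we get for $k\ge0$
\[
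\E I^{k+1}\le\sum_i\E\big[\Im G_{ii}\,(I^{(i)}+1/\eta)^k\big]\le\pi\,\E(I+2/\eta)^k .
\]
The same holds for minors. So all moments of $I$ are bounded in $n$, and the mean eigenvalue density is at most one. Consequently $\tr f_K(H_n)$ and $\tr f_K^2(H_n)$ converge jointly, in law and in all moments, to the corresponding statistics of $\Xi_{g,\vartheta}$.

By Cauchy--Schwarz, $\E|\Sigma_1|\le|z|+g\,\E\tr|G^{(1)}|=O(\sqrt n)$. Therefore, locally uniformly in $z\in\C^+$,
\[
\E\tr G(z)=\E\int_{-n/2}^{n/2}\frac{ds}{s-\Sigma_1}\to\ii\pi ,
\]
because the integral is always $O(\log n)$, and is $\ii\pi+o(1)$ when $|\Sigma_1|\le n^{3/4}$. In particular, the intensity of $\Xi_{g,\vartheta}$ is one. By \eqref{eq:ES}, \eqref{eq:schur} and \eqref{eq:pick},
\[
\Var\tr G\le\E\int_\R\frac{|\Sigma_1'|^2}{|s-\Sigma_1|^2}\,ds=\pi\,\E\frac{|\Sigma_1'|^2}{\Im\Sigma_1}\le\frac{\pi(\eta+\pi g)}{\eta^2}.
\]
Also $\E\|G^{(T)}\|_{\HS}^2\le\pi/\eta$. So $\Sigma_T(z)$ is tight for fixed $T$ and $z$, and
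\[
\E|\Sigma_1(z)-z-\ii\pi g|^2\le C/\eta+o(1)
\]
locally uniformly in $\eta\ge1$. Cauchy's formula then gives $\E|\Sigma_1'(\ii K)-1|^2\le CK^{-3}+o(1)$ for $K\ge2$.

Let $K'=K+\pi g$ and $\Psi=\tr G(\ii K)-\sum_i(d_i-\ii K')^{-1}$. Then $\E\Psi\to0$, and by \eqref{eq:ES},
\[
\Var\Psi\le\E\int_\R\Big|\frac{\Sigma_1'}{s-\Sigma_1}-\frac1{s-\ii K'}\Big|^2ds
\le2\pi\,\E\Big[\frac{|\Sigma_1'-1|^2}K+\frac{|\Sigma_1-\ii K'|^2}{K^3}\Big]\le\frac C{K^4}+o(1).
\]
Take imaginary parts and let $n\to\infty$. The standard deviations of $\Xi_{g,\vartheta}(f_K)$ and $\mathcal P(f_{K'})$ differ by $O(K^{-2})$, and $\Var\mathcal P(f_{K'})=\pi/(2K')$. This proves the expansion in part 1. The corresponding variance is $\pi/(2K)$ for the Poisson process and $O(K^{-2})$ for $\Sine$, so the other claims in part 1 follow.

\subsection{Failure of universality}

We use Minami's two-site average \cite{Minami}. At $z=\ii\eta$,
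\[
\sum_{\alpha\ne\beta}f_\eta(\lambda_\alpha)f_\eta(\lambda_\beta)=(\tr\Im G)^2-\tr(\Im G)^2=\sum_{i\ne j}\det\Im G_{\{i,j\}}.
\]
Let $\Sigma=\Sigma_{\{1,2\}}$, which is independent of $d_1$ and $d_2$. We have $\det\Im G_{\{1,2\}}=\det\Im\Sigma\,/\,|\det(\diag(d_1,d_2)-\Sigma)|^2$. Integrating first over $d_1$ and then over $d_2$ gives
\[
\iint_{\R^2}\det\Im G_{\{1,2\}}
=\int_\R\frac{\pi\det\Im\Sigma\;ds}{|s-\Sigma_{22}|^2\Im\Sigma_{11}+\Im\big(\Sigma_{12}^2(s-\overline{\Sigma_{22}})\big)}
=\pi^2\sqrt{\frac{\det\Im\Sigma}{\det\Im\Sigma+|\Sigma_{12}|^2}} .
\]
Since $\Sigma$ is tight and $\Im\Sigma\ge\eta$, restricting the integral to $[-n/2,n/2]^2$ changes its expectation by $o(1)$.

Now take $\eta=s\sqrt g$ with $s>0$ fixed, and let $\sqrt g\,\vartheta_{12}$ be the $(1,2)$ entry of $H_n$. Uniformly in $n$,
\[
\E|\Im\Sigma_{jj}-\eta|\le\pi g,\qquad \E|\Sigma_{12}+\sqrt g\,\vartheta_{12}|^2\le\pi g^2/\eta .
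\]
Both errors are $o(\sqrt g)$ in probability as $g\to0$. Letting $n\to\infty$ and then $g\to0$, we find that the points $p_\alpha$ of $\Xi_{g,\vartheta}$ satisfy
\[
\lim_{g\to0}\E\sum_{\alpha\ne\beta}f_{s\sqrt g}(p_\alpha)f_{s\sqrt g}(p_\beta)=\pi^2\,\E\frac s{\sqrt{s^2+\vartheta^2}} .
\]
As a function of $s^2$, the quantity $\E(s^2+\vartheta^2)^{-1/2}$ is the Laplace transform of $v\mapsto(\pi v)^{-1/2}\E e^{-v\vartheta^2}$. So it determines the law of $|\vartheta|$, which proves part 2. \qed

\section{The three regimes: proof of Theorem \ref{thm:general}}\label{sec:three}

By translation, assume that $x=0$.

\subsection{Delocalized regime}

Suppose that $\gamma\to\infty$. For $w$ in a compact subset of $\C^+$,
\[
\frac{\E\Phi(\gamma w)-E}\gamma=w-\pv\int\frac{w\,\nu(s)}{s(s-\gamma w)}\,ds .
\]
By \eqref{eq:flat}, the region $|s|>\ell$ contributes $Rw+o(1)$ to the integral. On $|s|\le\ell$, the constant $\gamma$ contributes $\ii\pi+o(1)$, and $\nu-\gamma$ contributes $O\big((\gamma/\ell)\log(\ell/\gamma)\big)$. Moreover $\Var\Phi(\gamma w)\le\int\nu(s)|s-\gamma w|^{-2}ds\le C$. By Cauchy's formula,
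\[
\gamma^{-1}(\Phi(\gamma w)-E)\to Zw-\ii\pi
\]
locally uniformly, in probability. By Hurwitz's theorem, with probability tending to one there is $\omega_0=\gamma(\ii\pi/Z+o(1))$ such that $\Phi(\omega_0)=E$ and $\Phi'(\omega_0)=Z+o(1)$. As $E$ is real, $q(\omega_0)=1$. Theorem \ref{thm:univ}, applied conditionally on $D$, gives the conclusions in this regime.

\subsection{A spectral gap for the far sites}

\begin{lemma}\label{lem:gap}
Let $X$ be standard, and let $D$ be deterministic with $q(0)\le1-\sigma$ and $|d_i|\ge r\ge1$ for all $i$. Let $E=\Phi(0)$ and $\varepsilon=r\sum_i|d_i|^{-3}$, and let $\omega(z)$ be the inverse from Lemma \ref{lem:inverse} at $\omega_0=0$. There is $c>0$ such that, with probability at least $1-C\varepsilon-Cr^{-1/2}$, the matrix $H$ has no eigenvalue in $[E-4cr,E+4cr]$ and
\[
|\Omega(z)-\omega(z)|\le r^{-1/2}\qquad\text{for all }|z-E|\le2cr .
\]
\end{lemma}

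\begin{proof}
Choose $c$ so small that $\omega(z)$ is defined and $q(\omega(z))\le1-\sigma/2$ for $|z-E|\le8cr$. There $\omega$ is real on $\R$, and $\Im\omega\asymp\eta$. Thus $\psi\le C$ and $M\ge(\eta/r)^2$.

For $z\in\C^+$ with $|z-E|\le7cr$, write $\lesssim$ for a bound in every $L^p$ up to a factor $C_p(r/\eta)^C$. Put $\Theta_i=\Sigma_i-\omega$ and $m_i=(d_i-\omega)^{-1}$. The local law, \eqref{eq:local} and Cauchy's formula give
\[
\Theta_i\lesssim1,\qquad G_{ii}\lesssim|d_i|^{-1},\qquad\Theta_i'\lesssim1/r,\qquad\Sigma_i'\lesssim1 .
\]
We have $\Omega-\omega=\sum_im_i^2(\Theta_i+\Theta_i^2G_{ii})$, and $\E\Theta_i=\E\Omega-\omega-\E[\Sigma_i'G_{ii}]$ by \eqref{eq:schur}. Hence
\[
\Phi'(\omega)(\E\Omega-\omega)=\sum_im_i^2\,\E\big[(\Theta_i^2-\Sigma_i')G_{ii}\big]\lesssim\varepsilon/r .
\]
Apply \eqref{eq:HS} to $\Omega-\omega$, with $\Delta=r$ and a function $f\ge\mathbf 1_{[-4c,4c]}$ supported in $(-5c,5c)$. It shows that the expected number of eigenvalues in $[E-4cr,E+4cr]$ is at most $C\varepsilon$.

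Next,
\[
\Omega-\Omega^{(i)}-\omega'm_i=(\Theta_i'+\omega'm_i\Theta_i)G_{ii}\lesssim(r|d_i|)^{-1}.
\]
By \eqref{eq:ES} and $\varepsilon\le1$, we get $\|\Omega-\omega\|_2\le Cr^{-1}(r/|\eta|)^C$. By symmetry this also holds in the lower half-plane. Let $P(z)=(1-(z-E)^2/(3cr)^2)^k$ with $k$ large. On the circle $|z-E|=3cr$ we have $|P|\le C(|\eta|/r)^k$, and $|P|$ is bounded below for $|z-E|\le2cr$. On the event that the gap is present, apply Cauchy's formula to $P\cdot(\Omega-\omega)$ on this circle. The expectation of $\sup_{|z-E|\le2cr}|\Omega-\omega|$ on that event is then at most $C/r$. Markov's inequality completes the proof.
\end{proof}

From now on $\gamma$ is bounded. Choose $r=r_N$ with $\gamma r\to\infty$ and $r/\ell\to0$. Set
\[
S=\{i:|d_i|\le r\},\qquad F=S^c,\qquad\hat E=-\sum_{i\in F}\frac1{d_i}.
\]
Then, in probability,
\begin{equation}\label{eq:far}
\frac{|S|}{2\gamma r}\to1,\qquad\sum_{i\in F}d_i^{-2}\to R,\qquad r\sum_{i\in F}|d_i|^{-3}\to0,\qquad\hat E-E=O_{\P}(1).
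\end{equation}
Indeed, $|S|$ is binomial with mean $(2+o(1))\gamma r$. By \eqref{eq:flat}, the second quantity has mean $R+o(1)$ and variance $O(r^{-2})$, and the third has mean $O(\gamma/r+r/\ell)$. The fourth has mean $O(\gamma r/\ell)$ and bounded variance.

Write $\hat G=G^{(S)}$ and $\hat\Omega=\Omega^{(S)}$. Apply Lemma \ref{lem:gap} to $H^{(S)}$. On an event of probability tending to one, to which we restrict ourselves,
\begin{equation}\label{eq:linear}
\hat\Omega(\hat E)=o(1),\qquad\hat\Omega'(z)=1/Z+o(1)\quad\text{for }|z-\hat E|=o(r).
\end{equation}
In particular $\|\hat G(\hat E)\|_{\HS}^2=\hat\Omega'(\hat E)-1\to R/Z$. Because of the gap, $\|\hat G(z)\|\le C/r$ and $\|\hat G(z)\|_{\HS}\le C$ for $|z-\hat E|\le2cr$. Write
\[
\Sigma_S=\hat\Omega-X_{SS}+Q,\qquad Q=X_{SF}\hat GX_{FS}-\tr\hat G .
\]
Conditionally on $D$ and $H^{(S)}$, the entries of $Q(z)$ are bounded in $L^2$. Moreover, for $j\in S$,
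\[
\E\sum_i|(\hat GX_{Fj})_i|^4\le C\|\hat G\|^2\|\hat G\|_{\HS}^2\le Cr^{-2}.
\]
Let $T\subset S$ be determined by $D$, and let $|\cdot|_\infty$ be the supremum norm of a vector. Cauchy's formula gives, uniformly in $|z-\hat E|\le cr$,
\begin{equation}\label{eq:Q}
\|Q_{TT}\|=O_{\P}(|T|),\qquad\|Q'_{TT}\|=O_{\P}(|T|/r),\qquad\sum_{j\in T}|\hat GX_{Fj}|_\infty=O_{\P}(|T|r^{-1/2}).
\end{equation}

For real $z$ in the gap we have $\Sigma_S'=1+X_{SF}\hat G^2X_{FS}\ge1$. So the ordered eigenvalues of the $T\times T$ block of $D_S-\Sigma_S(z)$ are strictly decreasing in $z$. Their zeros are the eigenvalues in the gap of the restriction of $H$ to $T\cup F$, with multiplicity. By Weyl's inequality, a uniform approximation of this block therefore locates those eigenvalues. A unit eigenvector $u$ of $H$ with eigenvalue $z$ in the gap satisfies
\begin{equation}\label{eq:vector}
(D_S-\Sigma_S(z))u_S=0,\qquad u_F=-\hat G(z)X_{FS}u_S,\qquad u_S^T\Sigma_S'(z)u_S=1 .
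\end{equation}

\subsection{Localized regime}

Suppose that $\gamma\to0$. Let $\gamma r$ tend to infinity so slowly that $\gamma^2r\to0$. Then $|S|=o_{\P}(1/\gamma)$ and $|S|r^{-1/2}=o_{\P}(1)$. Also $\|X_{SS}\|=O_{\P}(|S|)$. By \eqref{eq:far}, \eqref{eq:linear} and \eqref{eq:Q}, uniformly for bounded $s$ and $z=E+Zs/\gamma$,
\[
\gamma(D_S-\Sigma_S(z))=\gamma D_S-s+o_{\P}(1),\qquad\Sigma_S'(z)=1/Z+o_{\P}(1)
\]
in operator norm. On bounded sets, the points of $\Xi_N$ are thus $\gamma d_i+o_{\P}(1)$. By \eqref{eq:flat}, these converge to the Poisson process of intensity one.

Since the Poisson process is simple, the first identity in \eqref{eq:vector} shows that $u_S$ has norm $o_{\P}(1)$ outside a single site. The third gives $|u_S|^2=Z+o_{\P}(1)$. The second, with \eqref{eq:Q}, gives $|u_F|_\infty=o_{\P}(1)$. All these estimates are uniform over the eigenvectors indexed by $\mathcal I$, which completes the proof in this regime.

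\subsection{Critical regime}

Suppose that $\gamma\to\gamma_\infty\in(0,\infty)$, so that $g=\gamma_\infty^2/Z$. Condition on $F$ and $(d_i)_{i\in F}$. By \eqref{eq:far} and a subsequence argument, it suffices to treat deterministic data for which the three limits in \eqref{eq:far} hold and $\hat E-E$ converges. Since $\Xi_{g,\vartheta}$ is stationary, we may then center at $\hat E$ instead of $E$.

The $d_i$ with $i\in S$ are i.i.d., with density proportional to $\nu$ on $[-r,r]$. The configuration $\{\gamma d_i\}_{i\in S}$ is admissible. This follows by the same computation as for uniform points, since \eqref{eq:flat} bounds the mean of the sum of reciprocals by $Cr/\ell$. In particular, for large $K$ the pair $(D,\hat E)$ is $K$-regular, with $\sigma=Z/2$, with probability close to one. For $L>K$, let
\[
T=\{i:|d_i|\le L\},\qquad A=S\setminus T .
\]

\noindent{\bf Eigenvalues.} As in the proof of Lemma \ref{lem:exist}, Lemma \ref{lem:removal} allows us to replace $H$ by $H^{(A)}$. The error vanishes as $N\to\infty$ and then $L\to\infty$. For fixed $L$ the size of $T$ is tight. So \eqref{eq:linear} and \eqref{eq:Q} give, uniformly for bounded $s$,
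\[
\big(D_S-\Sigma_S(\hat E+Zs)\big)_{TT}=Y-s+o_{\P}(1),\qquad Y=D_T+X_{TT}-Q_{TT}(\hat E).
\]
Hence the eigenvalues of $(H^{(A)}-\hat E)/Z$ in bounded sets are those of $Y$, up to $o_{\P}(1)$.

Condition on $D$ and $H^{(S)}$, and evaluate $\hat G$ at $\hat E$. For a real symmetric $T\times T$ matrix $\mathsf c$, the variable $\tr(\mathsf cQ_{TT})$ is a centered quadratic form in the entries of $X_{TF}$. Its matrix is $\mathsf c\otimes\hat G$, whose norm tends to zero. Its variance is
\[
\|\hat G\|_{\HS}^2\sum_{i<j}(2\mathsf c_{ij})^2+v_N\sum_i\mathsf c_{ii}^2,\qquad v_N=2\|\hat G\|_{\HS}^2+(\E\xi^4-3)\sum_i\hat G_{ii}^2 .
\]
The variable $v_N$ is bounded and depends only on $H^{(S)}$. Along a further subsequence, which does not depend on $L$, it converges in law to some $v$. By Lemma \ref{lem:clt}, given $v$, the entries of $Q_{TT}(\hat E)$ on and above the diagonal become independent centered Gaussians. Their variance is $R/Z$ off the diagonal and $v$ on it, and they are independent of $D_T$ and $X_{TT}$.

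Given $v$, the limit of $\gamma Y$ therefore has a diagonal of the form \eqref{eq:noisy}, with $n=\gamma_\infty L$. Its off-diagonal entries are independent copies of
\[
\gamma_\infty\big(\xi+\sqrt{R/Z}\,\xi_{\rm G}\big)=\sqrt g\,\vartheta .
\]
By Lemma \ref{lem:exist}, its eigenvalues converge to $\Xi_{g,\vartheta}$ as $L\to\infty$, for every value of $v$. This proves the convergence of $\Xi_N$.

\medskip\noindent{\bf Eigenvectors.} By part 2 of Lemma \ref{lem:removal} and admissibility, $\max_{\alpha\in\mathcal I}|(u_\alpha)_A|$ tends to zero in probability as $N\to\infty$ and then $L\to\infty$. By \eqref{eq:linear} and \eqref{eq:Q}, uniformly for real $z=\hat E+O(1)$,
\[
(\Sigma_S')_{TT}=1/Z+o_{\P}(1),\qquad\|\hat GX_{FS}\|^2\le\|\Sigma_S'\|=O_{\P}(1),
\]
and the last bound does not involve $L$. So \eqref{eq:vector} and \eqref{eq:Q} give, uniformly over $u=u_\alpha$ with $\alpha\in\mathcal I$,
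\[
|u_T|^2=Z+o_{\P}(1)+O_{\P}(|u_A|),\qquad|u_F|_\infty=o_{\P}(1)+O_{\P}(|u_A|).
\]
As $u_F$ does not depend on $L$, it follows that $|u_F|_\infty=o_{\P}(1)$. Finally, on the event $|T|\le k$,
\[
|u_T|^2\le\mathsf m_k(u)\le|u_T|^2+|u_A|^2+k|u_F|_\infty^2 .
\]
Letting $N\to\infty$, then $k\to\infty$, and then $L\to\infty$ completes the proof. \qed

\appendix
\section{The two models: proofs of Theorems \ref{thm:values}, \ref{thm:vectors} and Corollary \ref{cor:RP}}

\begin{proof}[Proof of Theorems \ref{thm:values} and \ref{thm:vectors}]
We apply Theorem \ref{thm:general} to $H=\sqrt NJ$. Let $\varsigma$ be the density of $\lambda(1-v)$, where $v$ has law $\mu$. As $u\downarrow0$,
\[
\varsigma(u)=2^ah(1)\lambda^{-b-1}u^b(1+O(u)),\qquad\varsigma'(u)=O(u^{b-1}).
\]
Also $\int\varsigma(u)u^{-2}du=\lambda_+^2/\lambda^2=:R$, so that $Z=1-R$.

Take $x=\sqrt N(\lambda-\delta)$ with $\delta>0$ small. Then $\gamma=\sqrt N\varsigma(\delta)$ and $E=\sqrt N\phi(\delta)$, where
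\[
\phi(\delta)=\lambda-\delta+\pv\int\frac{\varsigma(u)}{u-\delta}\,du=L_+-\delta\Big(1-\pv\int\frac{\varsigma(u)}{u(u-\delta)}\,du\Big).
\]
In the last integral, the region $u>2\delta$ contributes $R+o(1)$ as $\delta\to0$, by dominated convergence. The region $u\le2\delta$ contributes $O(\delta^{b-1})$, as one sees by subtracting $\varsigma(\delta)/\delta$ from $\varsigma(u)/u$. Thus $\phi(\delta)=L_+-(Z+o(1))\delta$. The function $\phi$ is continuous near zero, since $\varsigma$ is Lipschitz there. So we can choose $\delta=(1+o(1))\kappa_N/Z$ with $\phi(\delta)=E_N$, and then $\gamma=(1+o(1))Z\sqrt N\rho_N$.

Let $\ell=c\sqrt N\delta$ with $c$ small. Then $\ell/\gamma\asymp\kappa_N^{1-b}\to\infty$ and $\ell\gamma\asymp N\kappa_N^{b+1}\to\infty$. The second condition in \eqref{eq:flat} follows from the bound on $\varsigma'$. The integral in the third condition equals $\int_{|u-\delta|>c\delta}\varsigma(u)(u-\delta)^{-2}du$, which tends to $R$ by the same splitting at $2\delta$. The normalizations in Theorem \ref{thm:general} agree with those in Theorems \ref{thm:values} and \ref{thm:vectors} up to factors $1+o(1)$.
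\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:RP}]
Write $t=t_N$, and take $H=\sqrt{N/t}\,V+X$ and $x=\sqrt{N/t}\,s$. Then
\[
\gamma=\sqrt{Nt}\,\varsigma(s),\qquad\sqrt{t/N}\,E=s-t\pv\int\frac{\varsigma(u)}{u-s}\,du .
\]
The principal value is bounded and continuous near $e$. So the last expression equals $e$ for some $s=e+O(t)$. With $\ell=c\sqrt{N/t}$ we have $\ell/\gamma\asymp1/t$ and $\ell\gamma\asymp N$. The second condition in \eqref{eq:flat} follows from the Lipschitz bound, and the integral in the third is at most $N/\ell^2=O(t)$. Theorem \ref{thm:general} applies with $R=0$.
\end{proof}

\end{document}
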